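\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bR}{\mathbf R}
\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bT}{\mathbf T}
\newcommand{\oT}{\overline{\mathbf T}}
\newcommand{\br}{\mathbf r}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Div}{Div}
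\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\LC}{LC}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rag}{rag}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\st}{st}

\begin{document}
\title[Realisable classes for arbitrary finite groups]{On realisable
Galois module classes for arbitrary finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every number field $F$ and every finite group $G$, we determine
the subgroup of $\Cl(O_FG)$ generated by the rings of integers of tame
$G$-extensions of $F$. It is cut out by the Brauer group of the
classifying stack of $G$, and it equals McCulloh's Stickelberger
subgroup if, for instance, $G$ is simple or $F$ contains the $|G|$-th
roots of unity. We deduce which locally free $O_FG$-modules are stably
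isomorphic to rings of integers of tame $G$-extensions of number
fields containing $F$. We also prove, for all $G$, a corrected form of
the local-global conjecture of Agboola and McCulloh. Finally we show
that, for $F\neq\bQ$, the conjecture that the realisable classes
themselves always form a group implies a positive solution to the
inverse Galois problem over $F$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite group and $F$ a number field. A tamely ramified
homomorphism $\pi:\Omega_F\to G$ defines a Galois $G$-algebra $F_\pi$,
whose ring of integers $O_\pi$ is locally free over $O_FG$. The
classes $(O_\pi)$ obtained in this way are called \textit{realisable},
and they form a subset $\cR(O_FG)$ of the locally free class group
$\Cl(O_FG)$. The basic inverse problem of relative Galois module
theory is to find the conditions that distinguish rings of integers
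among all locally free modules.

McCulloh defined a subgroup $\St(O_FG)$ of $\Cl(O_FG)$, the kernel of
a Stickelberger homomorphism, which contains $\cR(O_FG)$ (see
\cite{Mc2}). He proved that the two coincide for abelian $G$
\cite{Mc1}, asked whether they always do, and conjectured that
$\cR(O_FG)$ is always a group. Later work has dealt with particular
families of soluble groups; see for example \cite{BS}, \cite{BGS}.
The work closest to ours is that of Agboola and McCulloh \cite{AM},
who recast the problem as a local-global conjecture in relative
$K$-theory and treat groups of odd order, under hypotheses on the
class number and the roots of unity of $F$.

In this paper we make no assumption on $G$ or on $F$. Write $B_0(G)$
for the Bogomolov multiplier of $G$, that is, the group of classes in
$H^2(G,\bQ/\bZ)$ that vanish on all abelian subgroups \cite{Bo}. Let
$w_F$ be the number of roots of unity in $F$, and put
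\[
b(F,G):=\begin{cases}
1 &\text{if $\mu_{|G|}\subseteq F$;}\\
|B_0(G)[w_F]| &\text{otherwise.}
\end{cases}
\]
Our first result concerns McCulloh's question (see Theorem
\ref{T:class} below).

\begin{theorem}\label{T:A}
The index in $\St(O_FG)$ of the group $\gen{\cR(O_FG)}$ generated by
the realisable classes divides $b(F,G)$. In particular,
\[
\gen{\cR(O_FG)}=\St(O_FG)
\]
if $B_0(G)=0$, if $\mu_{|G|}\subseteq F$, or if $(|G|,w_F)=1$.
\end{theorem}

The group $B_0(G)$ vanishes for every finite simple group \cite{Ku}.

For an exact description in all cases we use the setting of \cite{AM}.
Each tame $\pi$ has a class $\Psi(\pi)$ in the relative $K$-group
$K_0(O_FG,F^c)$, which maps to $(O_\pi)$ under the natural surjection
$\partial^0$ onto $\Cl(O_FG)$. An element of this group is
\textit{locally cohomological} if at each place $v$ it is the class of
some tame $\pi_v:\Omega_{F_v}\to G$. Agboola and McCulloh conjectured
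that every such element is of the form $\Psi(\pi)$ \cite[Conjecture
6.5]{AM}. As it stands this fails for $G=S_3$ and $F=\bQ$ (Example
\ref{E:S3}), but a linear version is true for all $G$.

Let $S$ be a finite set of finite places containing those that divide
$|G|$. Write $\LC(O_FG)_S$ for the set of locally cohomological
elements that are unramified at $S$, and $K\cR(O_FG)_S$ for the subset
of those of the form $\Psi(\pi)$. In Section \ref{S:brauer} we define
a subgroup $\cB(G)$ of the Brauer group of the classifying stack of
$G$ over $F$. Let $\LC(O_FG)^{\cB}_S$ consist of those elements of
$\LC(O_FG)_S$ for which the $\pi_v$ can be chosen so that
$\sum_v\inv_v\alpha(\pi_v)=0$ for all $\alpha\in\cB(G)$. We prove the
following (see Theorems \ref{T:K} and \ref{T:class}).

\begin{theorem}\label{T:B}
The sets $K\cR(O_FG)_S$ and $\LC(O_FG)^{\cB}_S$ generate the same
subgroup of $K_0(O_FG,F^c)$. Its index in $\gen{\LC(O_FG)_S}$ divides
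$b(F,G)$, and its image under $\partial^0$ is $\gen{\cR(O_FG)}$.
\end{theorem}

The group $\gen{\cR(O_FG)}$ answers a question about field extensions.
Taylor's theorem \cite{Ta} describes $O_N$ as a $\bZ G$-module for a
tame $G$-extension $N/E$ with any base field $E$. With $\bZ$ replaced
by $O_F$, the corresponding inverse problem has the following complete
solution. Let $j:\Cl(O_F)\to\Cl(O_FG)$ be given by extension of
scalars.

\begin{theorem}\label{T:C}
Let $N/E$ run over the tame Galois extensions of number fields with
$\Gal(N/E)\simeq G$ and $E\supseteq F$.

(a) For every sufficiently large $n$, the set of classes
$(O_N)-(O_EG)\in\Cl(O_FG)$ with $[E:F]=n$ is equal to
$\gen{\cR(O_FG)}$.

(b) The set of all classes $(O_N)\in\Cl(O_FG)$ is equal to the group
$\gen{\cR(O_FG)}+j(\Cl(O_F))$.
\end{theorem}

For example, if $G$ is simple and $F$ has class number one, then a
locally free $O_FG$-module of large rank is isomorphic to such a ring
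$O_N$ if and only if its class lies in $\St(O_FG)$.

We do not prove that $\cR(O_FG)$ is itself a group. Since its
definition allows Galois algebras, one might hope to do so without
realising $G$ as a Galois group over $F$. Our last result shows that
this is not possible.

\begin{theorem}\label{T:D}
Suppose that $F\neq\bQ$. For every $G$ there is a prime $\ell$ with
the following property. If $\cR(O_F[G\times C_\ell])$ is a group, then
every class in $\gen{\cR(O_FG)}$ is realised by a tame field extension
of $F$ with Galois group $G$. Hence McCulloh's conjecture over $F$
implies that every finite group is the Galois group of a tame
extension of $F$.
\end{theorem}

Let us indicate how Theorems \ref{T:A} and \ref{T:B} are proved. A
character that kills all realisable classes can be written as a sum of
local terms, and so gives a reciprocity law $\sum_vf_v(\pi_v)=0$ for
$G$-extensions of $F$. Our main technical result, Theorem \ref{T:rec},
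says that every such law comes from a Brauer class. For a $p$-group
this follows from a Grunwald theorem in which all auxiliary primes
split in a prescribed field. We obtain that theorem by applying the
supersoluble descent of Harpaz and Wittenberg \cite{HW2} to a variety
whose local points force the splitting. For general $G$ we corestrict
the Brauer classes attached to the Sylow subgroups, and use metacyclic
extensions to show that nothing is left over. No insoluble extension
of $F$ is needed.

Several of the ideas involved are due to others. Passage to Sylow
subgroups underlies the theorem of \cite{HW1} on zero-cycles, and
descent on an auxiliary variety is used in \cite{HW2} to prescribe
norms. (Demeio \cite{De} has extended this descent to soluble groups;
we do not need the extension.) Splitting conditions on auxiliary
primes go back to Scholz and Reichardt. The residues of Section
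\ref{S:brauer} are those of Loughran and Santens \cite{LS}, and related
local calculations appear in \cite{LA}. The proof of Theorem \ref{T:C}
combines the Godeaux--Serre construction with the familiar use of
Hilbert irreducibility to move a zero-cycle along a curve. That of
Theorem \ref{T:D} adapts the use of units modulo $\ell$ in
\cite{GRRS}.

The paper is arranged as follows. Sections \ref{S:local} and
\ref{S:brauer} contain local calculations for resolvends and for
Brauer classes. The Grunwald theorem is proved in Section \ref{S:p},
and reciprocity laws are classified in Section \ref{S:rec}. Sections
\ref{S:K} and \ref{S:class} apply this to relative $K$-groups and to
class groups. Theorems \ref{T:C} and \ref{T:D} are proved in Sections
\ref{S:fields} and \ref{S:igp}.
\medskip

\noindent{\bf Notation and conventions.}

For a field $K$ we write $K^c$ for an algebraic closure and $\Omega_K$
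for $\Gal(K^c/K)$. A \textit{local field} is a finite extension $K$ of
a completion $F_v$; if $K$ is archimedean, then $O_K=K$ and every
extension of $K$ is tame. The invariant and reciprocity maps are
$\inv_K$ and $\rec_K$, the latter sending uniformisers to arithmetic
Frobenius elements. The localisation at $w$ of a global homomorphism
$\pi$ is $\pi_w$.

Homomorphisms are continuous. Apart from the virtual characters of
finite groups, characters take values in $\bQ/\bZ$. Class groups and
relative $K$-groups are written additively, and the class of a locally
free $O_FG$-module $M$ of rank $n$ is $(M)=[M]-n[O_FG]$. References to
\cite{AM} follow the numbering of its final arXiv version.

\section{Local extensions}\label{S:local}

We begin by describing tame local homomorphisms and their resolvends.

\subsection{Inertia types}
An \textit{inertia type} is an injective homomorphism
$\iota:\mu_e\to G$, where $e\geq1$ and $\mu_e\subseteq F^c$. We put
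\[
Z_\iota:=\{(t,\omega)\in G\times\Omega_F:\
t\iota(\zeta)t^{-1}=\iota(\omega\zeta)\text{ for all }\zeta\in\mu_e\}.
\]
The kernel of $Z_\iota\to\Omega_F$ is the centraliser $C_G(\iota)$.
The image is $\Omega_{F(\iota)}$ for a subfield $F(\iota)$ of
$F(\mu_e)$.

Let $K$ be a non-archimedean local field. Choose an $F$-embedding
$F^c\to K^c$, a uniformiser $\varpi$ and a compatible system of roots
of $\varpi$. Let $\phi$ be a Frobenius element fixing those roots
whose index is prime to the residue characteristic. For $t\in G$ let
$\pi_t:\Omega_K\to G$ be the unramified homomorphism with
$\pi_t(\phi)=t$. The structure of the tame Galois group shows that
every tame $\pi:\Omega_K\to G$ is uniquely of the form
\begin{equation}\label{E:param}
\pi=(\iota\circ k_\varpi)\cdot\pi_t,\qquad
k_\varpi(\omega)=\omega(\varpi^{1/e})/\varpi^{1/e}.
\end{equation}
We call $(\iota,t)$ the \textit{parameters} of $\pi$. The pairs that
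occur are those for which $e$ is prime to the residue characteristic
and $(t,\phi)\in Z_\iota$.

\subsection{Resolvends}
Let $R_G$ be the group of virtual $F^c$-valued characters of $G$, and
$A_G$ the subgroup of those with trivial determinant. Let $\bT$ and
$\oT$ be the $F$-tori with these character groups. Restriction to
$A_G$ gives an exact sequence
\begin{equation}\label{E:rag}
1\to G^{ab}\to\bT\xrightarrow{\rag}\oT\to1.
\end{equation}
For a local field $K$, the determinant map $\Det:(K^cG)^\times\to
\bT(K^c)$ is Galois equivariant, and we put
$U_K:=\Det((O_KG)^\times)$. As $O_{F_v}G$ is semilocal, we have
$N_{K/F_v}(U_K)\subseteq U_{F_v}$.

If $\pi:\Omega_K\to G$ is tame, then the resolvend
$\br\in(K^cG)^\times$ of an $O_KG$-generator of $O_\pi$ satisfies
$\br^\omega=\br\cdot\pi(\omega)$. We set
\[
\Psi_K(\pi):=\Det(\br)\in\bT(K^c)/U_K.
\]
Thus $\rag\Psi_K(\pi)\in\oT(K)/\rag(U_K)$. For $\pi=\pi_t$ the
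resolvends in question are exactly the elements
$\br\in(O_{K^{nr}}G)^\times$ with $\br^\phi=\br t$ \cite[Corollary
3.3]{AM}.

If $\chi\in R_G$ and $\chi\circ\iota$ contains $\zeta\mapsto\zeta^i$
with multiplicity $m_i$, the Stickelberger pairing is given by
$\gen{\chi,\iota}=\sum_{i=0}^{e-1}m_ii/e$. It is integral on $A_G$,
and so defines a cocharacter $\Theta_\iota:\mathbf G_m\to\oT$, which is
defined over $F(\iota)$ \cite[Proposition 10.2]{AM}. McCulloh's
Stickelberger factorisation \cite[Theorem 7.9 and the proof of
Proposition 10.5]{AM} states that, if $\pi$ has parameters
$(\iota,t)$, then
\begin{equation}\label{E:stick}
\Psi_K(\pi)=\Psi_K(\pi_t)\cdot\bigl[\chi\mapsto\varpi^{\gen{\chi,\iota}}\bigr].
\end{equation}

\begin{lemma}\label{L:nr}
Let $v$ be finite and let $K/F_v$ be a finite extension.

(a) The map $t\mapsto\Psi_K(\pi_t)$ is a homomorphism on $G$.

(b) We have
$N_{K/F_v}(\rag\Psi_K(\pi_t))=\rag\Psi_{F_v}(\pi_t)^{e(K/F_v)}$.
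\end{lemma}

\begin{proof}
(a) Choose resolvends $\br_s,\br_t,\br_{st}$ as above and put
$y=\br_s\br_t\br_{st}^{-1}$. Then $y^{-1}y^\phi$ is a product of
commutators. For $m\geq1$, Greenberg's construction identifies
$(O_{K^{nr}}G/\varpi^m)^\times$ with the geometric points of a
connected algebraic group over the residue field of $K$. Its
commutator subgroup is closed and connected, so by Lang's theorem it
contains an element $c$ with $c^{-1}c^\phi=y^{-1}y^\phi$. Then
$yc^{-1}$ is fixed by $\phi$, and so is the reduction of some
$y_m\in(O_KG)^\times$. Hence $\Det(y)\equiv\Det(y_m)\bmod\varpi^m$.
Since $U_K$ is compact, $\Det(y)\in U_K$.

(b) Let $K_0$ be the maximal unramified subextension of $K/F_v$, of
degree $d$, and let $\phi$ now be the Frobenius of $F_v$. Choose
$\br\in(O_{F_v^{nr}}\gen t)^\times$ with $\br^{\phi^d}=\br t$. Then
$\Det(\br)$ represents $\Psi_K(\pi_t)$, and $\rag\Det(\br)$ lies in
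$\oT(K_0)$. Its norm from $K_0$ to $F_v$ is $\rag\Det(\br')$, where
$\br'=\prod_{i=0}^{d-1}\br^{\phi^i}$. As $(\br')^\phi=\br't$, the
result follows.
\end{proof}

\subsection{Hecke systems}
Brauer classes and characters of $\Cl(O_FG)$ will both give rise to
functions of the following kind.

\begin{definition}
A \textit{Hecke system} $f$ for $G$ assigns an element
$f_K(\pi)\in\bQ/\bZ$ to each local field $K$ and each conjugacy class
of tame homomorphisms $\pi:\Omega_K\to G$, with $f_K(1)=0$. We require
that there be characters $\ve_v$ of $G$, one for each finite $v$ and
almost all zero, and characters $\rho_\iota$ of $\Omega_{F(\iota)}$,
such that
\begin{equation}\label{E:hecke}
f_K(\pi)=e(K/F_v)\,\ve_v(t)+\rho_\iota(\rec_K\varpi)
\end{equation}
whenever $K$ is non-archimedean and $\pi$ has parameters $(\iota,t)$,
for any of the choices made in \eqref{E:param}.
\end{definition}

\begin{lemma}\label{L:rigid}
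Suppose that $f_{F_v}$ vanishes on unramified homomorphisms for all
finite $v$, and vanishes identically for almost all $v$. Then all
$\ve_v$ and $\rho_\iota$ are zero, and so $f_K=0$ for every
non-archimedean $K$.
\end{lemma}

\begin{proof}
The first hypothesis gives $\ve_v=0$. For almost every prime of
$F(\iota)$ of degree one over $F$, the type $\iota$ occurs over the
corresponding completion. The second hypothesis shows that
$\rho_\iota$ kills the Frobenius elements of almost all such primes,
so $\rho_\iota=0$ by the Chebotarev density theorem.
\end{proof}

\section{The Brauer group}\label{S:brauer}

In this section we evaluate Brauer classes on tame homomorphisms.

Let $G\times\Omega_F$ act on $(F^c)^\times$ through $\Omega_F$, and let
$\Br(G)$ be the group of classes in
$H^2(G\times\Omega_F,(F^c)^\times)$ that vanish on $1\times\Omega_F$.
It is killed by $|G|$. For a field $K\supseteq F$ and a homomorphism
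$\pi:\Omega_K\to G$, pulling back along
$\omega\mapsto(\pi(\omega),\omega)$ gives a class
$\alpha(\pi)\in\Br(K)$. If $E/F$ is finite and $\pi:\Omega_E\to G$,
then
\begin{equation}\label{E:abhn}
\sum_w\inv_{E_w}\alpha(\pi_w)=0.
\end{equation}

Write $\bar\alpha$ for the image of $\alpha$ in
$H^2(G,(F^c)^\times)\simeq H^2(G,\bQ/\bZ)$, and put
\[
\cB(G):=\{\alpha\in\Br(G):\bar\alpha\in B_0(G)\}.
\]
We call $\alpha$ \textit{algebraic} if $\bar\alpha=0$. By the
Hochschild--Serre spectral sequence, the algebraic classes are those
given by $\alpha(\pi)=a\cup\pi^{ab}$ with $a\in H^1(F,\widehat G)$,
where $\widehat G=\Hom(G,(F^c)^\times)$.

\begin{proposition}\label{P:res}
Let $\alpha\in\Br(G)$. There are characters $\ve_v$ of $G$, almost all
zero, and characters $\rho_\iota$ of $Z_\iota$ such that
\begin{equation}\label{E:res}
\inv_K\alpha(\pi)=e(K/F_v)\,\ve_v(t)+\rho_\iota(t,\rec_K\varpi)
\end{equation}
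whenever $\pi$ has parameters $(\iota,t)$. We have $\alpha\in\cB(G)$ if
and only if each $\rho_\iota$ vanishes on $C_G(\iota)$. In that case
$f^\alpha_K(\pi):=\inv_K\alpha(\pi)$ is a Hecke system.
\end{proposition}

\begin{proof}
As $\Br(F_v^{nr})=0$, the localisation of $\alpha$ at $v$ is inflated
from $H^2(G\times\widehat\bZ,(F_v^{nr})^\times)$. The valuation maps it
to a class in $H^2(G\times\widehat\bZ,\bZ)$, that is, to a character
of $G\times\widehat\bZ$. This character is trivial on $\widehat\bZ$,
and we call it $\ve_v$. It is zero for almost all $v$, because a
cocycle representing $\alpha$ is unramified and unit-valued almost
everywhere. The definition of $\inv_K$ gives \eqref{E:res} for
$\pi=\pi_t$.

Now pull $\alpha$ back along the homomorphism
\[
\mu_e\rtimes Z_\iota\to G\times\Omega_F;\qquad
(\zeta,(t,\omega))\mapsto(\iota(\zeta)t,\omega).
\]
Since $H^2(\mu_e,(F^c)^\times)=0$, the quotient of
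$H^2(\mu_e\rtimes Z_\iota,(F^c)^\times)$ by the classes inflated from
$Z_\iota$ embeds in
\[
H^1(Z_\iota,\Hom(\mu_e,(F^c)^\times))=\Hom(Z_\iota,\bZ/e\bZ).
\]
Let $z$ be the $\mu_e$-valued $1$-cocycle given by the first
projection. For $\rho\in\Hom(Z_\iota,\bZ/e\bZ)$, the class $\rho\cup z$
vanishes on $Z_\iota$ and maps to $\pm\rho$. The pull-back of $\alpha$
is therefore
\begin{equation}\label{E:split}
\inf(\alpha|_{Z_\iota})+\rho\cup z
\end{equation}
for a unique $\rho$. Pull this back along
$\omega\mapsto(k_\varpi(\omega),(\pi_t(\omega),\omega))$. The first
term gives $\alpha(\pi_t)$. The second gives a cyclic algebra with
invariant $\pm\rho(t,\rec_K\varpi)/e$, the sign depending only on
conventions. This proves \eqref{E:res} with $\rho_\iota=\pm\rho/e$.

For $t\in C_G(\iota)$, the restriction of \eqref{E:split} to
$\mu_e\times\gen t$ has commutator pairing
$(\zeta,t)\mapsto\zeta^{\pm\rho(t,1)}$. A class on an abelian group
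with coefficients in $(F^c)^\times$ is zero exactly when its
commutator pairing is trivial. The remaining assertions follow.
\end{proof}

Let $\cB_1(G)$ be the subgroup of $\cB(G)$ generated by the algebraic
classes and by the classes $\alpha$ with $f^\alpha=0$.

\begin{proposition}\label{P:index}
The index $[\cB(G):\cB_1(G)]$ divides $b(F,G)$.
\end{proposition}

\begin{proof}
The class $\bar\alpha\in\Hom(H_2(G,\bZ),(F^c)^\times)$ is fixed by
$\Omega_F$, and so is killed by $w_F$. Hence the index divides
$|B_0(G)[w_F]|$.

Suppose that $\mu_{|G|}\subseteq F$, and let $\beta\in B_0(G)$ have
order $m>1$. Then $|G|>2$, so $F$ has no real places. For $s\in G$ the
class $\beta$ vanishes on $\gen s$, so $m\cdot|s|$ divides $|G|$.
Represent $\beta$ by a central extension $\widetilde G$ of $G$ by
$\mu_m\subseteq F$. This defines a class $\alpha\in\cB(G)$ with
$\bar\alpha=\beta$, and it suffices to show that every tame local
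$\pi$ lifts to $\widetilde G$.

Let $q$ be the order of the residue field, and let $s$ and $t$ be the
images under $\pi$ of a generator of tame inertia and of $\phi$. Lift
them to $\tilde s$ and $\tilde t$, with $\tilde s$ of order prime to
$q$. This order divides $|G|$, hence also $q-1$. Thus $s$ and $t$
commute, and so do their lifts, because $\beta\in B_0(G)$. Therefore
$\tilde t\tilde s\tilde t^{-1}=\tilde s^{\,q}$, and $\pi$ lifts.
\end{proof}

\section{Groups of prime power order}\label{S:p}

Let $P$ be a non-trivial finite $p$-group. The aim of this section is
the following result. Its point is that the group $B$ does not depend
on the local data.

\begin{theorem}\label{T:grun}
Let $M_0/F$ be a finite Galois extension such that
$\mu_{2p}\subseteq M_0$ and $[M_0:F(\mu_p)]$ is a power of $p$. There
is a finite subgroup $B$ of $\cB(P)$ with the following property.

Let $\Sigma$ be a finite set of places. For $v\in\Sigma$ let
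$\pi_v:\Omega_{F_v}\to P$ be given, trivial if $v$ is real, and suppose
that $\sum_{v\in\Sigma}\inv_v\alpha(\pi_v)=0$ for all $\alpha\in B$.
Then there is a homomorphism $\Pi:\Omega_F\to P$ such that

(i) $\Pi_v$ is conjugate to $\pi_v$ for all $v\in\Sigma$;

(ii) every place outside $\Sigma$ at which $\Pi$ ramifies is finite,
prime to $p$, and totally split in $M_0$.
\end{theorem}

We use the following case of supersoluble descent. Here $\Br_{nr}$
denotes the unramified Brauer group.

\begin{theorem}[{\cite[Theorem 3.1]{HW2}}]\label{T:HW}
Let $X$ be a smooth, geometrically integral $F$-variety, and let
$Y\to X$ be a $P$-torsor with $Y$ geometrically integral and
rationally connected. Let $(x_v)\in\prod_vX(F_v)$ be orthogonal to
$\Br_{nr}(X)$, and let $\Sigma$ be a finite set of places. Then there
are a homomorphism $\Pi:\Omega_F\to P$ and points $x'_v\in X(F_v)$,
arbitrarily close to $x_v$ for $v\in\Sigma$, such that for every $v$
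the fibre of $Y$ at $x'_v$ is the torsor defined by $\Pi_v$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{T:grun}]
We proceed in five steps.
\smallskip

I. \textit{The group $B$.} Each non-trivial
$\gamma\in\Gal(M_0/F)$ of $p$-power order fixes $\mu_p$. Choose
$b_\gamma\in M_0^\gamma$ such that $b_\gamma^{1/p}$ generates the
subextension of degree $p$ of $M_0/M_0^\gamma$. If $p=2$ and $\gamma$
moves $\sqrt{-1}$, take $b_\gamma=-1$. Let $M/F$ be a finite Galois
extension containing $M_0$, $\mu_{|P|}$ and the $|P|$-th roots of all
the $b_\gamma$. Let $B$ be the group of $\alpha\in\Br(P)$ that vanish
on $\Hom(\Omega_{F_v},P)$ for almost all $v$ totally split in $M$.

Apply \eqref{E:res} at places that split totally in a large enough
extension of $M$. For $\alpha\in B$ we find that $\rho_\iota$ vanishes
on $C_P(\iota)$, so $B\subseteq\cB(P)$. If $v\nmid p$ is finite and
splits in $M$, then $H^1(F_v,P^{ab})$ is generated by the images of
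homomorphisms into cyclic subgroups of $P$. By local duality and the
Chebotarev theorem, the algebraic classes in $B$ therefore lie in
$H^1(M/F,\widehat P)$. Hence $B$ is finite.
\smallskip

II. \textit{Test data.} Put $\pi_v=1$ for $v\notin\Sigma$. Choose a
finite Galois extension $M'/F$ containing $M_0$, with group $\Gamma$,
whose completion at each $v\in\Sigma$ contains the field cut out by
$\pi_v$, and whose completion at each $v\mid2$ contains a biquadratic
extension of $F_v$. Then, for every $v$,
\begin{equation}\label{E:graph}
\text{the image of $\Omega_{F_v}$ in $P\times\Gamma$ meets $P\times1$
trivially.}
\end{equation}
Enlarge $\Sigma$ to contain the places dividing $p\infty$, those
ramified in $M'$, and those above which some $b_\gamma$ is not a unit.
As $\pi_v=1$ at the new places, this is harmless.

A \textit{test datum} is a triple
$(s,t,\gamma)\in P\times P\times\Gamma$ such that $s\neq1$, $t$
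normalises $\gen s$, and $\gamma$ has $p$-power order and acts
non-trivially on $M_0$. To it we attach the $p$-group
$D=\gen{(s,1),(t,\gamma)}$, the element $b=b_{\gamma|M_0}$, and a
character $\kappa$ of $D$ with $\kappa(s,1)\neq0$, chosen as follows.

If $D$ is cyclic, take $\kappa$ faithful. Otherwise the two generators
form a basis of the Frattini quotient, and we take $\kappa$ of order
$p$. In this case, if $p=2$ and the cyclic group
$D_0=D\cap(1\times\Gamma)$ moves $\sqrt{-1}$, we also require that
$\kappa(D_0)=0$. This can be arranged by adding to $\kappa$ the
character that gives the action on $\sqrt{-1}$.
\smallskip

III. \textit{The variety.} Embed $P$ in some $\SL_n(F)$ and put
$X_0=\SL_n/P$. For any field $K\supseteq F$, every $P$-torsor over $K$
is a fibre of $\SL_n\to X_0$. The map $\SL_{n,M'}\to X_0$ is a torsor
under $P\times\Gamma$. For each test datum let $X_D=\SL_{n,M'}/D$,
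which is finite and \'etale over $X_0$ and carries the cyclic Azumaya
algebra $(\kappa,b)$. Take the Weil restriction along $X_D\to X_0$ of
the associated Severi--Brauer scheme, and let $X\to X_0$ be the fibre
product of these over all test data. This morphism is smooth and
proper, and its geometric fibres are products of projective spaces.
The $P$-torsor $Y=X\times_{X_0}\SL_n$ over $X$ is a geometrically
rational variety.

Let $x\in X_0(F_v)$ have torsor $\pi$. The fibre of $X_D$ at $x$ is a
product of local fields $K$. Each comes with a homomorphism
$\Omega_K\to D$, whose image $D_K$ is the intersection of $D$ with a
conjugate of the image of $\Omega_{F_v}$ in $P\times\Gamma$. The point
$x$ lifts to $X(F_v)$ if and only if $(\kappa,b)_K=0$ for all test data
and all such $K$. We then say that $\pi$ \textit{lifts}.
\smallskip

IV. \textit{Local points.} We prove three claims.

(a) \textit{Every $\pi_v$ lifts.} By \eqref{E:graph}, $D_K$ embeds in
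$\gen\gamma$. If $D$ is cyclic, its subgroup of order $p$ lies in
$P\times1$, so $D_K=1$ and $(\kappa,b)_K=0$. Otherwise $\kappa$ and
$b^{1/p}$ define extensions of $K$ of degree at most $p$ inside the
cyclic extension with group $D_K$. If either is trivial, then
$(\kappa,b)_K=0$. If not, they coincide, and $(\kappa,b)_K$ is a
multiple of the symbol $(b,b)_K=(b,-1)_K$ of degree $p$. This vanishes
unless $p=2$ and $\sqrt{-1}\notin K$, in which case $b=-1$.

Now $(-1,-1)_K\neq0$ only if $K=\bR$ or $K$ has odd degree over
$\bQ_2$. In the second case the image of $\Omega_K$ in $\Gamma$ would
not be cyclic, by the choice of $M'$. In the first case $\pi_v=1$, so
$D_K\subseteq D_0$. As $D_K$ moves $\sqrt{-1}$, we have
$\kappa(D_K)=0$. This proves (a).

(b) \textit{If $v\notin\Sigma$ splits totally in $M$, then every $\pi$
lifts.} Indeed, inertia maps into $P\times1$, so $\kappa\circ\rec_K$ is
killed by $|P|$ on $O_K^\times$. On the other hand $b$ is the $|P|$-th
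power of a unit of $K$.

(c) \textit{If $v\notin\Sigma$ and some ramified $\pi$ lifts, then $v$
splits totally in $M_0$.} As $\pi$ is tamely ramified and $P$ is a
$p$-group, $\mu_p\subseteq F_v$. So the Frobenius of $v$ in
$\Gal(M_0/F)$ has $p$-power order. Suppose that it is non-trivial. Let
$K/F_v$ be the unramified extension whose degree is the prime-to-$p$
part of the order of Frobenius in $\Gamma$. The image of $\Omega_K$ in
$P\times\Gamma$ is then the group $D$ of a test datum in which $(s,1)$
generates inertia, and $K$ occurs in the fibre of $X_D$. The unit $b$
is not a $p$-th power in $K$, so it generates the maximal $p$-quotient
of $O_K^\times$. As $\kappa$ is ramified, $(\kappa,b)_K\neq0$. This is
a contradiction.
\smallskip

V. \textit{Descent.} The geometric generic fibre of $X\to X_0$ has
trivial Brauer group, and its Picard group is a permutation module. So
every element of $\Br(X)$ comes from $\Br(F(X_0))$. All fibres are
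geometrically integral, so the class it comes from has trivial
residues on $X_0$, and lies in $\Br(X_0)$ by purity \cite[Section
3.7]{CTS}. Over $F^c$ the variety $\SL_n$ has only constant units, and
its Picard and Brauer groups vanish. Hence
\[
\Br(X_0)=H^2(P\times\Omega_F,(F^c)^\times)=\Br(F)\oplus\Br(P).
\]
An unramified class vanishes on $X(F_v)$ for almost all $v$. By (b),
$\Br_{nr}(X)$ is therefore contained in the image of $\Br(F)\oplus B$.

By (a) there are points $x_v\in X(F_v)$ with torsors $\pi_v$, and by
hypothesis $(x_v)$ is orthogonal to $\Br_{nr}(X)$. The torsor of a
point is locally constant, so Theorem \ref{T:HW} gives a homomorphism
$\Pi$ satisfying (i) such that every $\Pi_v$ lifts. Now (c) gives (ii).
\end{proof}

\section{Reciprocity laws}\label{S:rec}

We return to an arbitrary finite group $G$, and show that all
reciprocity laws for tame $G$-extensions are instances of
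\eqref{E:abhn}.

Fix a finite set $S$ of finite places containing those that divide
$|G|$, and fix the choices in \eqref{E:param} for each $F_v$. A local
or global homomorphism is \textit{admissible} if it is tame, and
unramified at the places of $S$. A global one is \textit{special} if it
is admissible and its image is metacyclic or of prime power order.

\begin{definition}
A \textit{reciprocity law} for $G$ is a family $f=(f_v)$ of
$\bQ/\bZ$-valued functions on conjugacy classes of admissible
homomorphisms $\Omega_{F_v}\to G$, with $f_v(1)=0$, such that:

(R1) if $v$ is finite and $\pi$ has parameters $(\iota,t)$, then
$f_v(\pi)=\ve_v(t)+h_v(\iota)$, where $\ve_v$ is a character of $G$
that is zero for almost all $v$, and $h_v$ is an arbitrary function;

(R2) $\sum_vf_v(\pi_v)=0$ for every special $\pi:\Omega_F\to G$.
\end{definition}

Each $\alpha\in\cB(G)$ gives a reciprocity law $f^\alpha$. Reciprocity
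laws restrict to subgroups, with the same set $S$.

\begin{theorem}\label{T:rec}
Every reciprocity law for $G$ is equal to $f^\alpha$ for some
$\alpha\in\cB(G)$.
\end{theorem}

Write $f\sim f'$ if $f_v$ and $f'_v$ agree on unramified homomorphisms
for all finite $v$, and are equal for almost all $v$.

\begin{proposition}\label{P:pgroup}
If $f$ is a reciprocity law for a $p$-subgroup $P$ of $G$, then
$f\sim f^\alpha$ for some $\alpha\in\cB(P)$.
\end{proposition}

\begin{proof}
We may assume that $P\neq1$. Choose a finite set $\Sigma_0$ containing
$S$, the infinite places and all $v$ with $\ve_v\neq0$, such that the
ring $O_{\Sigma_0}$ of $\Sigma_0$-integers is principal. Put
\[
M_0=F\bigl(\mu_{2|P|},(O_{\Sigma_0}^\times)^{1/|P|}\bigr),
\]
and let $B$ be given by Theorem \ref{T:grun}.

Suppose that $u\notin\Sigma_0$ splits totally in $M_0$, and let
$\pi:\Omega_{F_u}\to P$ have type $\iota$. By local class field theory,
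$\iota\circ k_\varpi$ gives a homomorphism
$O_{F_u}^\times\to\iota(\mu_e)$, and this kills $O_{\Sigma_0}^\times$.
It therefore extends to a global homomorphism into $\iota(\mu_e)$ that
is trivial at $\Sigma_0$ and ramified only at $u$. By (R2) we have
$h_u(\iota)=0$. Thus $f_u=0$.

For $v$ finite and $\pi:\Omega_{F_v}\to P$ admissible, let
$\beta_v(\pi)$ be the character $\alpha\mapsto\inv_v\alpha(\pi)$ of
$B$. For any finite family of admissible $\pi_v$ at distinct finite
places,
\begin{equation}\label{E:imp}
\sum\beta_v(\pi_v)=0\quad\Longrightarrow\quad\sum f_v(\pi_v)=0.
\end{equation}
To see this, prescribe the trivial homomorphism at the remaining
places of $\Sigma_0$, and apply (R2) to the homomorphism $\Pi$ of
Theorem \ref{T:grun}.

As $B$ is finite, there is a finite set $\Sigma_1\supseteq\Sigma_0$
such that each value $y$ taken by some $\beta_v$ with
$v\notin\Sigma_1$ is taken at infinitely many places. Apply
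\eqref{E:imp} to $|B|$ homomorphisms with value $y$, and vary one of
them. We find that $f_v(\pi)$ is the same for all pairs $(v,\pi)$ with
$v\notin\Sigma_1$ and $\beta_v(\pi)=y$, and that it is killed by $|B|$.

Consider all pairs $(v,\pi)$ with $v$ finite and $\pi$ admissible,
where $\pi$ is unramified if $v\in\Sigma_1$. Suppose that an integral
combination of such pairs is killed by $\beta$. At each $v\in\Sigma_1$
both $\beta_v(\pi_t)$ and $f_v(\pi_t)$ are homomorphisms in $t$, so the
terms at $v$ can be replaced by a single term with coefficient one.
Any other term, with coefficient $n$, can be replaced by $n'\geq0$
terms with the same value of $\beta$ at new and distinct places, where
$n'\equiv n\bmod|B|$. These changes affect neither $\beta$ nor $f$, so
by \eqref{E:imp} the combination is killed by $f$. Hence, on these
pairs, $f$ is the composite of $\beta$ with a character of
$\Hom(B,\bQ/\bZ)$. Such a character is an element $\alpha$ of $B$.
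\end{proof}

\begin{proposition}\label{P:meta}
Let $f$ be a reciprocity law for $G$ with values in $\bQ_p/\bZ_p$ and
with all $\ve_v$ zero. Suppose that, for almost all $v$, the function
$f_v$ vanishes on homomorphisms whose image is a $p$-group. Then
$f=0$.
\end{proposition}

\begin{proof}
At a finite place, $f_v(\pi)$ depends only on the restriction of $\pi$
to inertia. In particular $f_v=0$ for $v\in S$. Let $v\notin S$ be
finite, and let $\pi:\Omega_{F_v}\to G$ have parameters $(\iota,t)$.

By the Grunwald--Wang theorem \cite[Chapter X]{AT} there is a
homomorphism $\Pi_1:\Omega_F\to\gen t$ that is trivial at $S$ and equal
to $\pi_t$ at $v$. (Wang's condition involves only the dyadic places,
and only when $|t|$ is even. The prescribed characters there are then
trivial.) Let $\Omega_F$ act on $C=\iota(\mu_e)$ by conjugation through
$\Pi_1$. Let $L/F$ be the abelian extension with
\[
\Omega_L=\{\omega\in\Omega_F:(\Pi_1(\omega),\omega)\in Z_\iota\}.
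\]
Then $v$ splits totally in $L$, and $\iota:\mu_e\to C$ is
$\Omega_L$-equivariant. For $x\in L^\times$ with Kummer cocycle $k_x$,
let $z_x$ be a cocycle representing
$\cores_{L/F}(\iota\circ k_x)\in H^1(F,C)$. Then $\Pi_x=z_x\cdot\Pi_1$
is a homomorphism into the metacyclic group $C\gen t$.

Let $\Sigma$ be a finite set with $v\notin\Sigma$ that contains $S$,
the infinite places, the places ramified in $\Pi_1$, and the places
other than $v$ at which the hypothesis on $f$ fails. Choose a modulus
$\mathfrak m$ of $L$, supported above $\Sigma$, such that every
$x\equiv1\bmod\mathfrak m$ is an $e$-th power at all places above
$\Sigma$. For such $x$, the homomorphisms $\Pi_x$ and $\Pi_1$ are
conjugate at each place of $\Sigma$, and $\Pi_x$ is special.

Consider the primes $\fQ$ of $L$ lying over places $u\notin\Sigma$ that
split totally in $L$. Every ray class modulo $\mathfrak m$ contains
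infinitely many of them. Using an embedding $F^c\to F_u^c$ that
induces $\fQ$, put
\[
R(\fQ,a):=f_u\bigl((\iota\circ k_\varpi)^a\cdot\Pi_{1,u}\bigr)
\qquad(a\in\bZ).
\]
Suppose that $x\equiv1\bmod\mathfrak m$ and $(x)=\prod\fQ_i^{a_i}$,
with the $\fQ_i$ lying over distinct places $u_i$. On inertia at $u_i$
we have $\Pi_x=(\iota\circ k_\varpi)^{a_i}$, and $\Pi_x$ is unramified
at all other places outside $\Sigma$. Subtracting (R2) for $\Pi_1$ from
(R2) for $\Pi_x$ gives
\[
\sum_iR(\fQ_i,a_i)=0.
\]
Taking two primes with exponents one shows that $R(\fQ,1)$ depends only
on the ray class of $\fQ$. Taking three shows that it is a character
$\eta$ of the ray class group. Taking $\fQ^a\fQ'$ then gives
$R(\fQ,a)=a\eta(\fQ)$.

Let $e'$ be the prime-to-$p$ part of $e$, and let $L'/L$ be cut out by
the prime-to-$p$ part of $\Pi_1$. If $\fQ\nmid v$ splits totally in
$L'$, then $(\iota\circ k_\varpi)^{e'}\cdot\Pi_{1,u}$ has image a
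$p$-group, and so $e'\eta(\fQ)=0$. The classes of these primes generate
a subgroup of index prime to $p$, and $\eta$ has $p$-power order.
Hence $\eta=0$. Taking $\fQ$ to be the prime above $v$ given by our
fixed embedding, we obtain $f_v(\pi)=R(\fQ,1)=0$.

Finally, let $v$ be real and let $s\in G$ have order two. Choose a
quadratic extension of $F$ that is ramified at $v$ and split at $S$ and
at the other real places. Applying (R2) to the corresponding
homomorphism onto $\gen s$ shows that $f_v=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rec}]
Each $p$-primary component of a reciprocity law $f$ is a reciprocity
law, and by Proposition \ref{P:meta} it vanishes if $p\nmid|G|$. So we
may assume that $f$ has values in $\bQ_p/\bZ_p$. Let $P$ be a Sylow
$p$-subgroup of $G$, and choose $\alpha_P\in\cB(P)$ with
$f|_P\sim f^{\alpha_P}$. Put
\[
\alpha=n\cdot\cores_P^G(\alpha_P),\qquad n[G:P]\equiv1\bmod|P|.
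\]
The double coset formula shows that corestriction maps $B_0(P)$ into
$B_0(G)$. So $\alpha\in\cB(G)$, and $\alpha$ has $p$-power order.

For $x\in G$ let $P_x=P\cap xPx^{-1}$. Let $\beta_x\in\cB(P_x)$ be the
pull-back of $\alpha_P$ along $y\mapsto x^{-1}yx$, minus the
restriction of $\alpha_P$. The double coset formula gives
\[
\alpha|_P-\alpha_P=n\sum_{x\in P\backslash G/P}\cores_{P_x}^P(\beta_x).
\]
As $f$ is invariant under conjugation in $G$, we have
$f^{\beta_x}\sim0$. By Lemma \ref{L:rigid}, $\beta_x$ vanishes on all
tame homomorphisms over all non-archimedean local fields. The value of
$\cores(\beta_x)$ at a tame homomorphism over $F_v$ is a sum of
corestrictions of such values, and so is zero when $v$ is finite.
Hence $f^\alpha|_P\sim f|_P$.

A $p$-primary character of $G$ that vanishes on $P$ is zero, and every
$p$-subgroup of $G$ is conjugate into $P$. So Proposition \ref{P:meta}
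applies to $f-f^\alpha$, and gives $f=f^\alpha$.
\end{proof}

\section{Relative $K$-groups}\label{S:K}

We now prove the assertions of Theorem \ref{T:B} that concern
$K_0(O_FG,F^c)$.

We need the following facts \cite[Theorem 5.4, Lemma 5.7 and
Proposition 5.9]{AM}. There is an injective homomorphism
\[
\lambda=(\lambda_v):K_0(O_FG,F^c)\to\prod_v\bT(F_v^c)/U_{F_v}
\]
with $\lambda_v(\Psi(\pi))=\Psi_{F_v}(\pi_v)$. For each $x$ there is an
element $x_\infty\in\bT(F^c)$ such that every $\lambda_v(x)$ is
represented in $x_\infty\bT(F_v)$.

A \textit{lift} of $x$ is a family $(\pi_v)$ of admissible
homomorphisms, almost all unramified, with
$\lambda_v(x)=\Psi_{F_v}(\pi_v)$ for all $v$. Thus $\LC(O_FG)_S$ is the
set of elements that have a lift, and $\LC(O_FG)_S^{\cB}$ is the set of
those that have a lift orthogonal to $\cB(G)$.

\begin{lemma}\label{L:ab}
If $(\pi_v)$ is a lift of $x$, then there is a unique homomorphism
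$\nu:\Omega_F\to G^{ab}$ with $\nu_v=\pi_v^{ab}$ for all $v$.
\end{lemma}

\begin{proof}
For $\omega\in\Omega_{F_v}$ we have
$x_\infty^{-1}x_\infty^\omega=\pi_v^{ab}(\omega)$. So the field of
definition of $\rag(x_\infty)$ has a place of degree one above every
$v$. A proper subgroup of a finite group misses some conjugacy class,
so by the Chebotarev theorem this field is $F$ (cf.\ \cite[Section
2]{AM}). We may therefore take
$\nu(\omega)=x_\infty^{-1}x_\infty^\omega$.
\end{proof}

\begin{theorem}\label{T:K}
The classes $\Psi(\pi)$ with $\pi$ special generate the group
$\gen{\LC(O_FG)_S^{\cB}}$. This group is equal to
$\gen{K\cR(O_FG)_S}$, and its index in $\gen{\LC(O_FG)_S}$ divides
$b(F,G)$.
\end{theorem}

\begin{proof}
Let $\Div$ be the free abelian group on the pairs $(v,c)$, where either
$v\notin S$ is finite and $c$ is a conjugacy class of non-trivial
inertia types occurring at $v$, or $v$ is real and $c$ is a conjugacy
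class of involutions. A lift $(\pi_v)$ determines $\nu$ as in Lemma
\ref{L:ab}, and an element $d\in\Div$ recording its ramification. Let
$\Delta\subseteq\Hom(\Omega_F,G^{ab})\times\Div$ be generated by the
pairs $(\nu,d)$ so obtained.

The image in $G^{ab}$ of the parameter $t$ of $\pi_v$ is $\nu(\phi_v)$.
By \eqref{E:stick}, Lemma \ref{L:nr}(a) and the injectivity of
$\lambda$, the rule $(\nu,d)\mapsto x$ therefore extends to a
surjective homomorphism $\Delta\to\gen{\LC(O_FG)_S}$. By
\eqref{E:hecke}, each $\alpha\in\cB(G)$ defines a character of
$\Delta$, given on lifts by $\sum_v\inv_v\alpha(\pi_v)$. This is zero
if $\alpha\in\cB_1(G)$, because $\nu$ is global.

Let $\Sigma$ be a finite set of primes generating the narrow class
group of $F$. If $(\nu,0)\in\Delta$, then $\nu$ is unramified at all
finite places. Hence the map
\[
\Delta\to(G^{ab})^\Sigma\times\Div;\qquad
(\nu,d)\mapsto((\nu(\phi_v))_{v\in\Sigma},d)
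\]
is injective. Let $\xi$ be a character of $\gen{\LC(O_FG)_S}$ that
kills $\Psi(\pi)$ for all special $\pi$. Pull it back to $\Delta$ and
extend it to $(G^{ab})^\Sigma\times\Div$. The components of the
extension form a reciprocity law. By Theorem \ref{T:rec}, $\xi$ is
therefore the character defined by some $\alpha\in\cB(G)$, and so it
kills $\LC(O_FG)_S^{\cB}$.

Since $K\cR(O_FG)_S\subseteq\LC(O_FG)_S^{\cB}$ by \eqref{E:abhn}, this
proves the first two assertions. It also shows that the group of all
such $\xi$ is a subquotient of $\cB(G)/\cB_1(G)$. Proposition
\ref{P:index} now gives the bound on the index.
\end{proof}

\begin{example}\label{E:S3}
One cannot avoid passing to the generated groups. Take $F=\bQ$, $G=S_3$
and $S=\{2,3\}$, so that $b(F,G)=1$. Let $\nu_2,\nu_3:\Omega_\bQ\to G$
cut out $\bQ(\sqrt5)$ and the cubic field of conductor $19$, and put
$x=\Psi(\nu_2)+\Psi(\nu_3)$. The first summand is trivial at $19$, and
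by Lemma \ref{L:nr}(a) the second is trivial at all other places. So
$x$ is locally cohomological.

If $x=\Psi(\pi)$, then $\pi^{ab}=\nu_2^{ab}$, and \eqref{E:stick} shows
that $\pi$ ramifies exactly at $5$ and $19$, with inertia groups of
orders $2$ and $3$. This gives a cyclic cubic extension of
$\bQ(\sqrt5)$, unramified outside $19$, that is not abelian over $\bQ$.
But $\bQ(\sqrt5)$ has class number one, and the unit $(1+\sqrt5)/2$ is
congruent to the non-cube $5$ modulo a prime above $19$. So the ray
class group modulo $19$ has $3$-rank one, which is accounted for by
$\nu_3$. Hence there is no such $\pi$.

This example also appears to be incompatible with \cite[Theorem
16.4]{AM}. We use nothing from Sections 15 and 16 of that paper.
\end{example}

\section{Locally free class groups}\label{S:class}

In this section we attach Hecke systems to characters of $\Cl(O_FG)$,
and complete the proofs of Theorems \ref{T:A} and \ref{T:B}.

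Fr\"ohlich's description of the class group \cite[Chapters I and
II]{Fr} reads
\[
\Cl(O_FG)\simeq\bT(\bA_F)\Big/\bT(F)\prod_vU_{F_v}.
\]
The class $(O_\pi)$ is represented by
$(\Psi_{F_v}(\pi_v)\Det(\br)^{-1})_v$, where $\br$ is the resolvend of
a normal basis generator of $F_\pi$; note that
$\rag\Det(\br)\in\oT(F)$. If $E/F$ is finite, the norm on ideles
induces a map $N_{E/F}:\Cl(O_EG)\to\Cl(O_FG)$. It sends the class of a
module $M$ of rank one to $(M)-(O_EG)$.

For finite $v$, let $\mathcal H_v\subseteq\oT(F_v)$ be the union of the
cosets $\rag\Psi_{F_v}(\pi)$ with $\pi$ unramified. For infinite $v$ we
allow all $\pi$. McCulloh's group $\St(O_FG)$, denoted
$\ker(\mathrm{Rag}')$ in \cite{Mc2}, consists of the classes of those
ideles $y$ with
\begin{equation}\label{E:St}
\rag(y)\in\oT(F)\cdot\prod_v\mathcal H_v\cdot
\prod_\iota N_{F(\iota)/F}\,\Theta_\iota(\bA_{F(\iota)}^\times).
\end{equation}
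It contains $\cR(O_FG)$, by \eqref{E:stick}.

\begin{proposition}\label{P:xi}
Let $\xi$ be a character of $\Cl(O_FG)$. There is a character
$\bar\xi$ of $\oT(\bA_F)/\oT(F)$ of finite order with
$\bar\xi\circ\rag=\xi$. For any such $\bar\xi$, the formula
\[
f_K(\pi)=\bar\xi_v\bigl(N_{K/F_v}\rag\Psi_K(\pi)\bigr)
\]
defines a Hecke system with
$\rho_\iota=\bar\xi\circ N_{F(\iota)/F}\circ\Theta_\iota$. For $E/F$
finite and $\pi:\Omega_E\to G$ tame, we have
\begin{equation}\label{E:sum}
\xi(N_{E/F}(O_\pi))=\sum_wf_{E_w}(\pi_w).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $y\in\bT(\bA_F)$ and $\rag(y)\in\oT(F)$. The image of
$\rag(y)$ in $H^1(F,G^{ab})$ under the connecting map of \eqref{E:rag}
is locally trivial, and hence trivial. So
$y\in\bT(F)\prod_vG^{ab}$, and $\xi(y)=0$ because
$G^{ab}\subseteq U_{F_v}$. An isogeny induces a proper map on idele
class groups, with cokernel of finite exponent. Thus $\xi$ defines a
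character of a closed subgroup of $\oT(\bA_F)/\oT(F)$, and any
extension $\bar\xi$ of it has finite order.

Formula \eqref{E:hecke} follows from \eqref{E:stick} and Lemma
\ref{L:nr}, where we view $\rho_\iota$ as a Galois character by class
field theory. Almost all $\ve_v$ vanish because $\bar\xi$ is
continuous. Formula \eqref{E:sum} follows from the descriptions of
$(O_\pi)$ and $N_{E/F}$ given above.
\end{proof}

\begin{theorem}\label{T:class}
(a) Let $\xi$ and $f$ be as in Proposition \ref{P:xi}. Then $\xi$ kills
$\cR(O_FG)$ if and only if $f=f^\alpha$ for some $\alpha\in\cB(G)$.

(b) The group $\gen{\cR(O_FG)}$ is generated by the classes $(O_\pi)$
with $\pi$ special, and so equals
$\partial^0\gen{\LC(O_FG)_S^{\cB}}$. It contains $N_{E/F}(\cR(O_EG))$
for every finite extension $E/F$.

(c) The index of $\gen{\cR(O_FG)}$ in $\St(O_FG)$ divides $b(F,G)$.
\end{theorem}

\begin{proof}
Suppose that $\xi$ kills $(O_\pi)$ for all special $\pi$. By
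\eqref{E:sum}, $f$ restricts to a reciprocity law. By Theorem
\ref{T:rec} it agrees on admissible homomorphisms with some $f^\alpha$.
This covers the archimedean fields, and Lemma \ref{L:rigid} applied to
$f-f^\alpha$ covers all the others. So $f=f^\alpha$ as Hecke systems.
Conversely, if $f=f^\alpha$, then \eqref{E:sum} and \eqref{E:abhn} show
that $\xi$ kills $N_{E/F}(\cR(O_EG))$ for all $E$. Together with
Theorem \ref{T:K}, this proves (a) and (b).

If the Hecke system of $\bar\xi$ is zero, then by Lemma \ref{L:rigid}
the character $\bar\xi$ kills the right-hand side of \eqref{E:St}, and
so $\xi$ kills $\St(O_FG)$. Let $\cB'$ be the group of
$\alpha\in\cB(G)$ such that $f^\alpha$ is the Hecke system of some
$\bar\xi$. It follows that $\alpha\mapsto\xi|_{\St(O_FG)}$ is a
well-defined homomorphism on $\cB'$. By (a), its image is the dual of
$\St(O_FG)/\gen{\cR(O_FG)}$.

Its kernel contains every $\alpha$ with $f^\alpha=0$. If $\alpha$ is
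algebraic and given by $a\in H^1(F,\widehat G)$, then $f^\alpha$ is the
Hecke system of
\[
\bar\xi(y)=\sum_v\inv_v(a\cup\delta y_v),
\]
where $\delta$ is the connecting map of \eqref{E:rag}. Here
$\bar\xi\circ\rag=0$. So the kernel contains $\cB_1(G)$, and (c)
follows from Proposition \ref{P:index}.
\end{proof}

\section{Field extensions}\label{S:fields}

We now prove Theorem \ref{T:C}, by deforming a finite collection of
Galois algebras into a single field extension.

\begin{proposition}\label{P:glue}
Let $\pi_1,\dots,\pi_m:\Omega_F\to G$ be tame, and let $H/F$ be a
finite extension. For every sufficiently large $n$ there are a field
$E$ of degree $n$ over $F$, linearly disjoint from $H$, and a tame
surjection $\pi:\Omega_E\to G$ with
$N_{E/F}(O_\pi)=\sum_i(O_{\pi_i})$.
\end{proposition}

\begin{proof}
Let $\bP$ be the projective space of the representation $(FG)^2$. The
group $G$ acts freely outside a closed subset $Z$ of codimension at
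least two. Put $\pi_0=1$. The twist of $\bP$ by $\pi_i$ is again a
projective space, so there are distinct rational points
$x_0,\dots,x_m$ of $(\bP\setminus Z)/G$ with torsors
$\pi_0,\dots,\pi_m$.

Cut $\bP/G$ by general hypersurfaces of large degree through these
points. By Bertini's theorem we obtain a smooth projective curve
$C\subseteq(\bP\setminus Z)/G$ containing them. Its inverse image $Y$
in $\bP$ is a $G$-torsor over $C$. Being a smooth complete
intersection, $Y$ is geometrically integral.

For each character of $\Cl(O_FG)$, fix a Hecke system as in Proposition
\ref{P:xi}. Choose a finite set $\Sigma$ of places, containing the
infinite ones, outside which all the associated $\ve_v$ vanish and
$Y\to C$ extends to a torsor over a proper model of $C$. By the
valuative criterion, the torsor at any closed point of $C$ is then
unramified outside $\Sigma$.

Let $n$ exceed both $m$ and twice the genus of $C$. By Riemann--Roch
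there is a morphism $\varphi:C\to\bP^1$ with
\[
\varphi^*(0)=x_1+\dots+x_m+(n-m)x_0.
\]
By Hilbert's irreducibility theorem with approximation \cite[Chapter
3]{Se}, there is an element $\tau\in F$, as close to $0$ as we wish at
the places of $\Sigma$, above which the fibre of $Y_H\to\bP^1_F$ is the
spectrum of a field. So $\varphi^{-1}(\tau)$ is the spectrum of a field
$E$ of degree $n$ that is linearly disjoint from $H$, and its torsor is
given by a surjection $\pi:\Omega_E\to G$.

Let $v\in\Sigma$. Over $F_v$ the fibre $\varphi^{-1}(\tau)$ has one
rational point close to each of $x_1,\dots,x_m$, and its other points
are close to $x_0$. By Krasner's lemma there are places
$w_1,\dots,w_m$ above $v$ with $E_{w_i}=F_v$ and $\pi_{w_i}$ conjugate
to $\pi_{i,v}$, and $\pi_w$ is trivial at all other $w\mid v$. Thus
$\pi$ is tame. The places outside $\Sigma$ contribute nothing to
\eqref{E:sum}, either for $\pi$ or for the $\pi_i$. So every character
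of $\Cl(O_FG)$ takes the same value on $N_{E/F}(O_\pi)$ as on
$\sum_i(O_{\pi_i})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:C}]
Each element of the finite group $\gen{\cR(O_FG)}$ is a sum of
realisable classes. So (a) follows from Proposition \ref{P:glue} and
Theorem \ref{T:class}(b). Write $\st$ for the Steinitz class. Since
$(O_EG)=j(\st(E/F))$, Theorem \ref{T:class}(b) also gives one inclusion
in (b).

For the other, let $c\in\gen{\cR(O_FG)}$. Choose $N/E$ with
$(O_N)-(O_EG)=-c$ and with $E$ linearly disjoint from the Hilbert class
field of $F$, so that the norm $\Cl(O_E)\to\Cl(O_F)$ is surjective. Let
$\mathfrak d$ be the discriminant of $N/E$. Put $h=|\Cl(O_FG)|$, and
let $m\equiv-1\bmod2h$ be a prime that is coprime to $\mathfrak d$.

Given an integral ideal $\mathfrak b$ of $E$ prime to $m\mathfrak d$,
choose a prime $\mathfrak p\nmid m\mathfrak{bd}$ such that
$\mathfrak{pb}^m=(a)$ with $a\equiv1\bmod m^2$. Put $E'=E(a^{1/m})$ and
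$N'=NE'$. The extension $E'/E$ is totally ramified at $\mathfrak p$ and
unramified outside $m\mathfrak p$. So $N'/E'$ is tame with group $G$,
and $O_{N'}=O_N\otimes_{O_E}O_{E'}$. Extension of scalars followed by
the norm is multiplication by $m$, whence
\[
(O_{N'})-(O_{E'}G)=-mc=c.
\]
The element $a$ is an $m$-th power at all places above $m$. So the
index of $O_E[a^{1/m}]$ in $O_{E'}$ is
$\mathfrak b^{m(m-1)/2}\mathfrak i$, where $\mathfrak i$ is supported
above $m$ and does not depend on $\mathfrak b$. Since
$m(m-1)/2\equiv1\bmod h$, we obtain
\[
(O_{E'}G)=j\bigl(m\cdot\st(E/F)-[N_{E/F}\mathfrak i]
-[N_{E/F}\mathfrak b]\bigr).
\]
As $\mathfrak b$ varies, this runs over all of $j(\Cl(O_F))$.
\end{proof}

\section{The inverse Galois problem}\label{S:igp}

To prove Theorem \ref{T:D}, we construct a class that can only be
realised by a field. Throughout this section $F\neq\bQ$.

\begin{lemma}[cf.\ \cite{GRRS}]\label{L:eta}
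There are distinct odd primes $\ell,q>|G|$ with $q\nmid\ell-1$, and an
idele class character $\eta$ of $F$ of order $q$ that is unramified
outside $\ell$.
\end{lemma}

\begin{proof}
Let $\widetilde F$ be the Galois closure of $F$ over $\bQ$. Choose
$\tau\in\Gal(\widetilde F/\bQ)$ of prime order $d$. After conjugation
we may assume that $\tau$ does not fix $F$ pointwise. Let $q>|G|$ be an
odd prime, unramified in $\widetilde F$, with $q\equiv1\bmod d$. Extend
$\tau$ to $\widetilde F(\mu_q)$ so that it acts with order $d$ on
$\mu_q$. The field
$L=\widetilde F(\mu_q,(O_{\widetilde F}^\times)^{1/q})$ is Galois over
$\bQ$ and has $q$-power degree over $\widetilde F(\mu_q)$. So $\tau$
extends to an automorphism of $L$ of order $d$.

Let $\ell>|G|$ be an odd prime, unramified in $L$, such that $\tau$ is
the Frobenius of a prime of $L$ above $\ell$. Let $\mathfrak l$ be the
prime of $F$ below it. Then $\ell\not\equiv1\bmod q$, while
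$\mathfrak l$ splits totally in $L$ because
$\gen\tau\cap\Gal(L/F)=1$. So $q$ divides
$|(O_F/\mathfrak l)^\times|$, and all units of $F$ are $q$-th powers
modulo $\mathfrak l$. Hence $q$ divides the order of the ray class
group modulo $\mathfrak l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:D}]
Take $\ell$, $q$ and $\eta$ as in Lemma \ref{L:eta}, and put
$\Gamma=G\times C_\ell$. For a cyclic subgroup $C$ of $G$, define
\[
\theta_C(g,x)=\begin{cases}
\ell|G|&\text{if $\gen g$ is conjugate to $C$ and $x\neq1$;}\\
0&\text{otherwise.}
\end{cases}
\]
The inner product of $\theta_C$ with any character of $\Gamma$ is both
rational and an algebraic integer. So $\theta_C$ is a rational-valued
virtual character. It vanishes on the $\ell$-regular elements of
$\Gamma$. By the Brauer--Nesbitt theorem, $\Det(u)(\theta_C)$ is
therefore a principal unit whenever $v\mid\ell$ and
$u\in(O_{F_v}\Gamma)^\times$. It follows that
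\[
\xi_C(y):=\eta(y(\theta_C))
\]
defines a character of $\Cl(O_F\Gamma)$ killed by $q$. A class induced
from a subgroup $H$ has a representative of the form
$\chi\mapsto y(\chi|_H)$. Hence
\begin{equation}\label{E:vanish}
\xi_C((O_\pi))=0\quad\text{if $\theta_C$ vanishes on the image of $\pi$.}
\end{equation}

We claim that $\xi_C$ does not kill $\cR(O_F\Gamma)$. Since
$q\nmid|\Gamma|$, we may take
$\bar\xi_C(y)=|\Gamma|^{-1}\eta(y(|\Gamma|\theta_C))$, the inverse
being taken modulo $q$. Its Hecke system has
\[
\rho_\iota=\gen{\theta_C,\iota}\cdot\eta\circ N_{F(\iota)/F}.
\]
If the claim were false, then by Theorem \ref{T:class}(a) this system
would be killed by $|\Gamma|$ as well as by $q$. All $\rho_\iota$ would
then vanish, by Lemma \ref{L:rigid}. As $[F(\iota):F]$ is prime to $q$,
this would give $\gen{\theta_C,\iota}\equiv0\bmod q$ for all $\iota$.
But if $\iota$ has image $C\times C_\ell$ and
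$\iota'(\zeta)=\iota(\zeta)^{-1}$, then
\[
\gen{\theta_C,\iota}+\gen{\theta_C,\iota'}
=\theta_C(1)-\frac1{\ell|C|}\sum_{\gamma\in C\times C_\ell}\theta_C(\gamma)
=-(\ell-1)\,[G:C]\,n_C,
\]
where $n_C$ is the number of generators of $C$. This is prime to $q$,
and the claim follows.

The group $G$ has fewer than $q$ cyclic subgroups, and the kernel of
each $\xi_C$ on $\gen{\cR(O_F\Gamma)}$ has index $q$. So there is a
class $y\in\gen{\cR(O_F\Gamma)}$ with $\xi_C(y)\neq0$ for all $C$. The
projection $\pr:\Gamma\to G$ and the inclusion of $G$ in $\Gamma$
induce maps $\pr$ and $\Ind$ on class groups that preserve realisable
classes. Given $c\in\gen{\cR(O_FG)}$, put
\[
y'=y+\Ind(c-\pr(y))\in\gen{\cR(O_F\Gamma)}.
\]
Then $\pr(y')=c$. As $\theta_C$ vanishes on $G$, we also have
$\xi_C(y')\neq0$ for all $C$.

If $\cR(O_F\Gamma)$ is a group, then $y'=(O_\pi)$ for some tame
$\pi:\Omega_F\to\Gamma$. By \eqref{E:vanish}, the image of
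$\pr\circ\pi$ contains a conjugate of every cyclic subgroup of $G$, and
so is equal to $G$. Thus $F_{\pr\circ\pi}$ is a field, tame over $F$
with group $G$, and its ring of integers has class $c$.
\end{proof}

\end{document}
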